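\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\title{Chaos and Exact Shape Control for Galerkin Truncations\\
of the Three-Dimensional Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
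\maketitle

\begin{abstract}
Galerkin truncations of the randomly forced Navier--Stokes equations are
expected to be chaotic at small viscosity.  Bedrossian and Punshon-Smith
proved this in two dimensions for frequency cutoffs $N\ge392$, with computer
assistance.  We prove it in three dimensions, and in two, for every cutoff
$N\ge2$ and every rectangular torus; forcing the lowest modes is enough.
The top Lyapunov exponent is at least $\nu^{1-\delta}$ for some $\delta>0$
and all small viscosities $\nu$, and the Lyapunov spectrum is simple at every
viscosity.

The proof rests on a criterion that involves only the first-order response
of the nonlinearity.  This response is symmetric and translation
equivariant, so the required Lie rank reduces to the connectivity of a graph
and a single isosceles triad.  A zero-sum identity then gives exact forward
control of the shape of an infinitesimal simplex of solutions, and finite
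control words give the growth rate.
\end{abstract}

\noindent\textbf{Keywords.} Lyapunov exponents; Navier--Stokes equations;
Galerkin truncation; bracket generation; one-sided control.

\section{Introduction}\label{sec:intro}

Do nearby solutions of the randomly forced Navier--Stokes equations separate
exponentially when the viscosity is small?  The question is difficult even
for Galerkin truncations.  Bedrossian, Blumenthal, and
Punshon-Smith~\cite{BBP,BBPsurvey} reduced it, for a class of systems
containing these truncations, to a Lie rank condition on the motion of
tangent directions.  The condition was verified for large two-dimensional
truncations in~\cite{BP}.  To our knowledge, the three-dimensional case has
remained open.  We settle it, without computer assistance.

\paragraph{Model.}
Let $d\in\{2,3\}$ and $N\ge2$.  Fix a rectangular $d$-torus, with frequency
lattice spanned by orthogonal vectors $e_1,\ldots,e_d$ of arbitrary lengths.
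We write frequencies in integer coordinates, let $|k|$ denote Euclidean
length, and put
\[
 \Lambda=\Bigl\{k=\sum_jk_je_j:\ k_j\in\mathbb Z,\ 0<\max_j|k_j|\le N\Bigr\}.
\]
Let $V$ be the space of real divergence-free vector fields with frequencies
in $\Lambda$, with the $L^2$ inner product, and let $n=\dim V$.  With $\Pi$
the orthogonal projection onto $V$, set
\[
 B(u,v)=-\tfrac12\Pi(u\cdot\nabla v+v\cdot\nabla u),\qquad
 F(u)=B(u,u),\qquad A=-\Delta.
\]
Then $\langle F(u),u\rangle=0$.  The \emph{response} of $F$ at $a\in V$ is the
linear map $R(a)=DF(a)=2B(a,\cdot)$.  The truncated equation is
\begin{equation}\label{eq:NS}
 du=\bigl(F(u)-\nu Au\bigr)\,dt+Q\,dW,\qquad Q\,dW=\sum_{i=1}^rq_i\,dW^i,
\end{equation}
where the $W^i$ are independent Brownian motions.  We assume throughout that
the forcing is \emph{saturating}: the span of $q_1,\ldots,q_r$ is invariant
under translations of the torus, and no proper subspace of $V$ containing it
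is closed under $B$.  The modes with $\max_j|k_j|=1$ are saturating for
every $N$ (Section~\ref{sec:triads}).

For $\nu>0$, equation~\eqref{eq:NS} has a unique stationary measure.  Let
$\lambda_1\ge\cdots\ge\lambda_n$ be the Lyapunov exponents, for this measure,
of the derivative $Du_t$ of the solution with respect to $u_0$.

\paragraph{Results.}
The exponents sum to $-\nu\tr A$, so volumes always contract.  At small
viscosity, lengths grow at a rate much larger than this.

\begin{theorem}[Chaos]\label{thm:chaos}
Let $d\in\{2,3\}$ and $N\ge2$, and fix a saturating forcing.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item There are $\delta,\nu_0>0$ such that $\lambda_1\ge\nu^{1-\delta}$ for
      $0<\nu<\nu_0$.
\item For every $\nu>0$, we have $\lambda_1>\lambda_2>\cdots>\lambda_n$.
\item For every $\nu>0$, every $u_0\in V$, and every $v\ne0$, almost surely
      $t^{-1}\log|Du_t\,v|\to\lambda_1$.
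\end{enumerate}
\end{theorem}

The matrix $Du_t$ describes the deformation of an infinitesimal simplex of
solutions.  Its \emph{shape} is $G=(\det Du_t)^{-1/n}Du_t$.  Without forcing,
the pair $(u,G)$ follows the field
\begin{equation}\label{eq:lift}
 X_\nu(u,G)=\bigl(F(u)-\nu Au,\ (R(u)-\nu A_0)G\bigr)
\end{equation}
on $V\times\SL(V)$, where $A_0$ is the traceless part of $A$.  A \emph{kick}
adds a multiple of some $q_i$ to $u$ and fixes $G$.

\begin{theorem}[Exact shape control]\label{thm:control}
For every $\nu\ge0$, finitely many kicks and forward flow segments of $X_\nu$
take any point of $V\times\SL(V)$ exactly to any other.
\end{theorem}

\paragraph{Approach.}
Our rank criterion resembles the one by which Guan~\cite{Guan} controls polygons through
centroid moves.  He derives full Lie rank from a symmetric first-order
response, using equivariance and irreducibility in place of higher brackets.
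A zero-sum identity and a maximal-rank word then remove the need for backward
motion; we adapt these two devices.  In our setting the symmetry is $R(a)b=R(b)a$, and Cartan's
classification of prolongations converts it into a rank criterion
(Section~\ref{sec:criterion}).  One triad formula verifies the criterion in
both dimensions (Section~\ref{sec:triads}), and one-sided control follows
(Section~\ref{sec:control}).  An entropy inequality separates the exponents
(Section~\ref{sec:entropy}).  Finally, averaging over a maximal-rank word
shows that the stationary law of tangent directions cannot concentrate,
which leads to the power bound (Section~\ref{sec:rate}).

\paragraph{Related work.}
Ergodicity under degenerate forcing is due to E and Mattingly~\cite{EM} for
$d=2$ and to Romito~\cite{Romito} for $d=3$.  The closest results on chaos
are~\cite{BBP}, for the Lorenz~96 model, and~\cite{BP}, for $d=2$ and
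$N\ge392$.  Both obtain $\lambda_1/\nu\to\infty$ by compactness, without a
rate.  The verification in~\cite{BP} uses computational algebraic geometry.

Several ingredients come from these papers: the Lie algebra generated by the
matrices $R(a)$, the control of Fisher information by $\lambda_1$, and the
shear between energy levels.  The underlying entropy inequalities go back to
Furstenberg, Ledrappier, and Baxendale~\cite{Furstenberg,Ledrappier,Baxendale};
see Lessa~\cite{Lessa} for the version on circles of flags.  The enlargement
of control directions in Section~\ref{sec:control} is the method of Jurdjevic
and Kupka~\cite{JK}.  The new steps are the rank criterion, its verification,
and the quantitative argument of Section~\ref{sec:rate}.

\section{A criterion for full Lie rank}\label{sec:criterion}

In this section $V$ is any real vector space of dimension $n\ge2$, and $B$ is
a nonzero symmetric bilinear map $V\times V\to V$.  We assume that the
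complexification is graded by a finite set
$\Lambda=-\Lambda\subset\R^d\setminus\{0\}$:
\[
 V_\C=\bigoplus_{k\in\Lambda}V_k,\qquad B(V_k,V_l)\subseteq V_{k+l},
\]
where $V_k\ne0$ exactly when $k\in\Lambda$.  Thus $B$ is equivariant under
the \emph{translations} $\sigma_y$, which act on $V_k$ by $e^{ik\cdot y}$.
An \emph{ideal} is a subspace $I\subseteq V_\C$ with
$B(V_\C,I)\subseteq I$.  It is \emph{graded} if it is the sum of the spaces
$I_k=I\cap V_k$.  Let $\fg$ be the Lie algebra generated by the matrices
$R(a)=2B(a,\cdot)$, $a\in V$.

We use the following consequence of the classification of Cartan and
Kobayashi--Nagano~\cite{Cartan,KN}; the list is also given in~\cite{MS}.
\begin{quote}
Let $\mathfrak h\subseteq\mathfrak{gl}(n,\C)$ be a complex Lie algebra acting
irreducibly.  Suppose that its first prolongation is nonzero, that is, some
nonzero symmetric bilinear map $\beta$ has $\beta(a,\cdot)\in\mathfrak h$ for
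all $a$.  Then $\mathfrak h$ contains the identity matrix, or
$\mathfrak h=\fsl(n,\C)$, or $\mathfrak h=\fsp(\omega)$ for a symplectic
form $\omega$.
\end{quote}

\begin{theorem}[Symmetric-response criterion]\label{thm:criterion}
Suppose that
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item the only graded ideals are $0$ and $V_\C$;
\item for some $k,l\in\Lambda$ there are $a\in V_k$ and $0\ne b\in V_l$ with
      $B(a,b)=0$ and $B(a,V_{-k-l})=V_{-l}$.
\end{enumerate}
Then $\fg=\fsl(V)$.
\end{theorem}

\begin{proof}
The response at an element of $V_k$ shifts the grading by $k\ne0$.  Hence all
responses, and all elements of $\fg_\C$, are traceless.

Next, $\fg_\C$ is irreducible.  An invariant subspace $I\ne0$ is an ideal.
Order $\Lambda$ by a linear functional that is injective on it, and let $I'$
be the span of the highest homogeneous components of elements of $I$.  An
echelon basis shows that $\dim I'=\dim I$.  If $c$ is homogeneous and
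$u\in I$ has highest component $u'$, then $B(c,u')$ is either zero or the
highest component of $B(c,u)$.  So $I'$ is a graded ideal, and (a) gives
$I=V_\C$.

Since $B$ is symmetric, it lies in the first prolongation of $\fg_\C$.  By
the classification, it remains to exclude $\fg_\C=\fsp(\omega)$.  In that
case translations normalize $\fsp(\omega)$, so by Schur's lemma each of them
multiplies $\omega$ by a scalar.  Consequently all pairs $(m,m')$ with
$\omega(V_m,V_{m'})\ne0$ have the same sum $m_0$.  Nondegeneracy gives
$m_0-\Lambda=\Lambda$, and summing over $\Lambda$ gives $m_0=0$.  Thus
$\omega$ pairs $V_l$ only with $V_{-l}$.  For $a,b$ as in (b) and every $c$,
\[
 \omega(B(a,c),b)=-\omega(c,B(a,b))=0.
\]
Hence $b$ is $\omega$-orthogonal to $V_{-l}$ as well, which is impossible.
\end{proof}

Some condition such as (b) is needed.  For the truncated Burgers equation,
the responses $R(a)u=-\Pi\partial_x(au)$ all lie in $\fsp(\omega)$ for
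$\omega(u,v)=\int u\,\partial_x^{-1}v$.

On $V\times\SL(V)$, define the fields $T_a=(a,0)$ for $a\in V$ and
$Z_C=(Cu,CG)$ for $C\in\fsl(V)$.  They generate the transitive action of the
volume-preserving affine group.  With the convention $[X,Y]=DY\,X-DX\,Y$, let
$\cL_\nu$ be the Lie algebra generated by the fields
$(\operatorname{ad}X_\nu)^jT_{q_i}$, $j\ge0$.

\begin{proposition}[Full rank]\label{prop:rank}
If $\fg=\fsl(V)$ and the forcing is saturating, then for every $\nu\ge0$ the
algebra $\cL_\nu$ contains all $T_a$ and all $Z_C$.  In particular, it has
full rank everywhere.
\end{proposition}

\begin{proof}
The algebra $\cL_\nu$ is invariant under $\operatorname{ad}X_\nu$, and
\begin{equation}\label{eq:brackets}
 [T_a,X_\nu]=Z_{R(a)}-\nu T_{Aa},\qquad [T_b,[T_a,X_\nu]]=2T_{B(a,b)}.
\end{equation}
By the second identity, $\{a:T_a\in\cL_\nu\}$ is closed under $B$, so it is
$V$.  By the first, $\{C:Z_C\in\cL_\nu\}$ contains every $R(a)$.  This set is
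a Lie algebra because $[Z_C,Z_D]=Z_{DC-CD}$, so it contains $\fg$.
\end{proof}

All these fields descend to $V\times\mathcal F$ for any homogeneous space
$\mathcal F$ of $\SL(V)$, and the rank remains full.  We keep the same names
for them when $\mathcal F$ is the unit sphere $S$ or a flag manifold.

\section{Triad identities}\label{sec:triads}

For Navier--Stokes, $V_k$ consists of the fields $ae^{ik\cdot x}$ with
$a\in\C^d$ and $a\cdot k=0$.  We identify such a field with its amplitude
$a$.  If $a\in V_k$, $b\in V_l$, and $k+l\in\Lambda$, then $B(a,b)$ is the
component of $-\frac i2\bigl((a\cdot l)b+(b\cdot k)a\bigr)$ orthogonal to
$k+l$.

Suppose that $k$ and $l$ are not collinear.  Let $\perp$ denote a quarter
turn in their plane and $z$ a unit normal to it; for $d=2$, omit all terms
containing $z$.  Write $a=\alpha k^\perp+\alpha'z$ and
$b=\beta l^\perp+\beta'z$.  Since $l^\perp\cdot k=-k^\perp\cdot l\ne0$,
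\begin{equation}\label{eq:triad}
 B(a,b)=-\frac i2(k^\perp\cdot l)
 \left(\alpha\beta\,\frac{|l|^2-|k|^2}{|k+l|^2}\,(k+l)^\perp
       +(\alpha\beta'-\alpha'\beta)\,z\right).
\end{equation}
In particular,
\begin{equation}\label{eq:onto}
 B(k^\perp,V_l)=V_{k+l}\qquad\text{if }|k|\ne|l|.
\end{equation}

\begin{proposition}[Navier--Stokes response]\label{prop:NS}
For $d\in\{2,3\}$, $N\ge2$, and every rectangular torus, $\fg=\fsl(V)$.
\end{proposition}

\begin{proof}
We check the hypotheses of Theorem~\ref{thm:criterion}.  Let $I\ne0$ be a
graded ideal, with support $\Sigma=\{k:I_k\ne0\}$.  A \emph{unit step} is a
move $k\mapsto k\pm e_j$ within $\Lambda$.

\emph{Ideals for $d=3$.}  Join $k$ and $m$ by an edge if they differ by a unit
step and are not collinear.  This graph is connected.  Indeed, change the
zero coordinates of a frequency to $1$, move each coordinate to $\pm1$
without changing its sign, and then change the coordinates $-1$ to $1$ one
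at a time.

Let $0\ne a\in I_k$, and let $m=k+l$ be adjacent to $k$.  In~\eqref{eq:triad},
take $b=z$ if $\alpha\ne0$ and $b=l^\perp$ if $\alpha=0$.  Either choice gives
$z\in I_m$.  Hence $\Sigma=\Lambda$, and each $I_m$ contains the normal to
the plane of $m$ and $e_j$ for every $e_j$ not collinear with $m$.  At least
two of these planes are distinct, so $I_m=V_m$.

\emph{Ideals for $d=2$.}  Each $V_k$ is a line.  By~\eqref{eq:onto}, if
$k\in\Sigma$, then $k+l\in\Sigma$ whenever $l,k+l\in\Lambda$, the vectors
$k,l$ are not collinear, and $|l|\ne|k|$.  This allows every unit step from a
point off the axes.  So $\Sigma$ contains a point on an axis, say $(t,0)$.
Taking $l=(-t,1)$ gives $(0,1)\in\Sigma$.  Taking $l=(\pm1,-1)$ then gives
$(\pm1,0)\in\Sigma$.  From these two points, the vectors $l=(\pm2,\pm1)$ lead
to all four points $(\pm1,\pm1)$.  In each of these moves $|l|>|k|$.  Unit
steps now reach all of $\Lambda$.

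\emph{An isosceles triad.}  Order the axes so that $|e_1|\le|e_2|$, and put
$k=e_1+e_2$ and $l=-e_1+e_2$.  Then $|k|=|l|<|k+l|$, and $k+l\in\Lambda$
because $N\ge2$.  Formula~\eqref{eq:triad} gives $B(k^\perp,l^\perp)=0$,
and~\eqref{eq:onto} gives $B(k^\perp,V_{-k-l})=V_{-l}$.
\end{proof}

By~\eqref{eq:onto}, $B(V_k,V_{\pm e_j})$ spans $V_{k\pm e_j}$ whenever $k_j$
and some other coordinate of $k$ are nonzero.  Such steps reach all of
$\Lambda$ from the points $(\pm1,\ldots,\pm1)$.  The modes with
$\max_j|k_j|=1$ are therefore saturating.

\section{Forward control of shape}\label{sec:control}

A \emph{word} consists of times $0\le t_1\le\cdots\le t_m$ and indices
$i_1,\ldots,i_m$.  For $\theta\in\R^m$, its \emph{endpoint map} $\Psi_\theta$
follows the flow during $[0,t_m]$ and applies the kick $\theta_jq_{i_j}$ at
time $t_j$.  The next lemma is Krener's maximal-rank
argument~\cite{Krener}, in the finite form used in~\cite{Guan}, with only the
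kicks as parameters.

\begin{lemma}[Words of full rank]\label{lem:words}
Let $M$ be $V\times\SL(V)$ or $V\times S$, and consider the flow of
$Y=X_\nu$ or $Y=-X_\nu$.  For every $w\in M$ there is a word such that
$\theta\mapsto\Psi_\theta(w)$ has rank $\dim M$ at some point.
\end{lemma}

\begin{proof}
The flow $\varphi^t$ of $Y$ is complete because $\langle F(u),u\rangle=0$.
Choose a word and a parameter value for which the rank is as large as
possible.  Freezing suitable parameters, we obtain a small embedded
submanifold $\Sigma$ of endpoints whose dimension is this rank.  For $t\ge0$,
each $T_{q_i}$ is tangent to $\varphi^t(\Sigma)$, since otherwise one more
kick would increase the rank.  Hence the pullbacks $(\varphi^t)^*T_{q_i}$ are
tangent to $\Sigma$, as are their derivatives
$(\operatorname{ad}Y)^jT_{q_i}$ at $t=0$.  Thus $\cL_\nu$ is tangent to
$\Sigma$, and Proposition~\ref{prop:rank} gives $\dim\Sigma=\dim M$.
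\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
Let $\mathcal A$ be the closure of the set reachable from a given point.
Call a smooth field \emph{available} if its forward flow preserves
$\mathcal A$.  The fields $X_\nu$ and $\pm T_{q_i}$ are available.  By
Lie--Trotter splitting and continuous dependence, the available fields form a
convex cone closed under local $C^1$ limits.

Let $U\subseteq V$ be a translation-invariant subspace such that $T_a$ is
available for all $a\in U$.  For $a\in U$ and $s\in\R$, the translated field
\begin{equation}\label{eq:translate}
 X_\nu(u+sa,G)=X_\nu+s\,[T_a,X_\nu]+s^2T_{F(a)}
\end{equation}
is available.  Dividing by $s^2$ and letting $s\to\infty$ makes $T_{F(a)}$
available, with one sign only.  If $a_1,\ldots,a_m$ is an orthonormal basis
of $U$, then $\sum_jF(a_j)$ does not depend on the basis.  It is therefore
translation invariant, and $0\notin\Lambda$ gives
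\[
 \sum_jF(a_j)=0.
\]
So $-T_{F(a_1)}$ is available too, for any unit vector $a_1\in U$.  By
polarization, we may enlarge $U$ by the span of $B(U,U)$.  Saturation leads
to $U=V$.

Now subtract the last term of~\eqref{eq:translate}, divide by $|s|$, and let
$s\to\pm\infty$.  By~\eqref{eq:brackets}, the fields $\pm Z_{R(a)}$ are
available.  The matrices $e^{tR(a)}$ generate $\SL(V)$ by
Proposition~\ref{prop:NS}, so $\mathcal A=V\times\SL(V)$.  Finally,
Lemma~\ref{lem:words} for $-X_\nu$ shows that the points from which a given
target is reachable include a nonempty open set.  The dense reachable set
meets it.
\end{proof}

\section{Entropy and spectral gaps}\label{sec:entropy}

Put $\eps=\nu^{3/2}$ and $x_t=\sqrt\nu\,u_{\sqrt\nu\,t}$.  With a rescaled
Brownian motion, the solution and its derivative $J_t=Dx_t$ satisfy
\begin{equation}\label{eq:scaled}
 dx=\bigl(F(x)-\eps Ax\bigr)\,dt+\sqrt\eps\,Q\,dW,\qquad
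 \dot J=\bigl(R(x)-\eps A\bigr)J.
\end{equation}
The exponents become $\chi_i=\sqrt\nu\,\lambda_i$, and
$\det J_t=e^{-\eps t\tr A}$.

We recall some standard facts.  Subtracting $\sqrt\eps\,QW$ turns the
equation for $x$ into an ordinary differential equation.  By the energy
identity, it defines a flow of diffeomorphisms of $V$ that depends
continuously on the path $W$.  It\^o's formula for $|x|^2$ and
Krylov--Bogolyubov averaging give a stationary measure $\mu$ with
\begin{equation}\label{eq:moment}
 \int\langle Ax,x\rangle\,d\mu\le\frac12\sum_i|q_i|^2.
\end{equation}
On $V\times\mathcal F$, with $\mathcal F$ a point, the sphere, or a flag
manifold, the induced process has generator
$X_\eps+\frac\eps2\sum_iT_{q_i}^2$.  Proposition~\ref{prop:rank} is the
parabolic H\"ormander condition for it.  By H\"ormander's
theorem~\cite{Hormander}, the process is strong Feller, its transition
probabilities are absolutely continuous, and its stationary measures have
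smooth densities.

The support of a stationary measure on $V$ is invariant under the flow of
every continuous path $W$.  It is thus invariant under unforced flow and, by
taking steep paths, under kicks.  By Theorem~\ref{thm:control}, it equals
$V$.  Distinct ergodic measures of a strong Feller process have disjoint
supports, so $\mu$ is unique.  Since $\mathcal F$ is compact, $\mu$ lifts to
a stationary measure on $V\times\mathcal F$.  Finally, \eqref{eq:moment}
makes $\sup_{s\le t}\log^+\|J_s^{\pm1}\|$ integrable, so Oseledets' theorem
applies.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}\textup{(iii)}]
By Oseledets' and Fubini's theorems, there is a $\mu$-null set $Z$ such that,
for $x\notin Z$, almost every $v\in S$ grows at rate $\chi_1$ almost surely.
The function $x_0\mapsto\Prob(x_1\in Z)$ is continuous and vanishes
$\mu$-almost everywhere, so it vanishes identically.  The law of
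$(x_1,J_1v/|J_1v|)$ is absolutely continuous for every starting point.  The
Markov property at time $1$ completes the proof.
\end{proof}

\begin{lemma}[Entropy inequality]\label{lem:entropy}
Let $Y_0,Y_1,j$ be positive random variables, with $Y_0,Y_1$ identically
distributed and $\log j$ integrable.  If $\xi=jY_1/Y_0$ has $\E\xi\le1$, then
\[
 \E(\sqrt\xi-1)^2\le2-2\,\E\sqrt\xi\le-\E\log j.
\]
\end{lemma}

\begin{proof}
The difference $\log Y_1-\log Y_0=\log\xi-\log j$ has integrable positive
part.  Truncate both $\log Y_1$ and $\log Y_0$ at $\pm L$.  The resulting
difference has mean zero, and its positive and negative parts increase with
$L$.  Monotone convergence gives $\E\log\xi=\E\log j$.  Now use
$2-2\sqrt\xi\le-\log\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}\textup{(ii)}]
Let $\mathcal F$ be the manifold of complete flags
$0=U_0\subset U_1\subset\cdots\subset U_n=V$.  Let $w_t$ be a stationary
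process on $V\times\mathcal F$, with smooth density $f$.  Write $d_k(t)$ for
the factor by which $J_t$ multiplies volume on the initial space $U_k$.
Given $x_0$ and $W$, the initial flag has an absolutely continuous law.  Hence
$t^{-1}\log d_k(t)\to\chi_1+\cdots+\chi_k$ almost surely, and Birkhoff's
theorem gives $\E\log d_k(t)=t(\chi_1+\cdots+\chi_k)$.

Fix $1\le i<n$.  Forgetting $U_i$ fibers $V\times\mathcal F$ by the circles of
lines in $U_{i+1}/U_{i-1}$.  Let $c$ be the conditional density of $f$ on
these circles with respect to angle.  It is smooth and positive on
$\Omega=\{f>0\}$.  The flow maps circles to circles, with derivative
$j_t=d_{i+1}d_{i-1}/d_i^2$ in absolute value.  A change of variables on each
circle shows that $\xi_t=j_tc(w_t)/c(w_0)$ has mean at most $1$.  By
Lemma~\ref{lem:entropy},
\[
 \E(\sqrt{\xi_t}-1)^2\le t(\chi_i-\chi_{i+1}).
\]

Suppose that $\chi_i=\chi_{i+1}$.  For almost every starting point in
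$\Omega$, the process $\log c(w_t)+\log j_t$ is then constant until $w_t$
leaves $\Omega$.  Its quadratic variation vanishes, so $T_q\log c=0$ on
$\Omega$ for $q=q_1,\ldots,q_r$.  Its drift vanishes too, so
$X_\eps\log c+\operatorname{div}'X_\eps=0$ on $\Omega$, where
$\operatorname{div}'$ is the divergence along the circles.  These identities
say that the local flows of the fields $T_q$ and $X_\eps$ preserve the
measures with density $c$ on the circles.  The property passes to brackets:
\[
 Y\log c+\operatorname{div}'Y=0\quad\text{on }\Omega,\qquad Y\in\cL_\eps.
\]
Choose $w=(x,U_\bullet)\in\Omega$.  Let $C$ be traceless and diagonal, with
distinct entries, in an orthonormal basis adapted to the flag.  The field
$Y=Z_C-T_{Cx}$ lies in $\cL_\eps$ and vanishes at $w$.  But
$\operatorname{div}'Y(w)=C_{i+1,i+1}-C_{ii}\ne0$, a contradiction.
\end{proof}

From now on $M=V\times S$, and $\Phi^t(x,v)=(x_t,J_tv/|J_tv|)$ is the random
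flow on $M$.  Fix a smooth stationary density $f$.  Let $w_0=(x_0,v_0)$ have
density $f$ and be independent of $W$, and put $w_t=\Phi^t(w_0)$.  Define
\begin{equation}\label{eq:xi}
 \xi_t=\frac{f(w_t)}{f(w_0)}\Jac\Phi^t(w_0)
      =\frac{f(w_t)}{f(w_0)}\,\frac{(\det J_t)^2}{|J_tv_0|^n},\qquad
 K=\Bigl(1+2\tr A+\frac{n\chi_1}\eps\Bigr)^{1/2}.
\end{equation}
Here $K\ge1$, since $n\chi_1\ge-\eps\tr A$.  The next lemma shows that $K$
controls the effect of each move on $f$.

\begin{lemma}[Almost invariance]\label{lem:invariance}
For $t>0$, $s\in\R$, and every $i$,
\begin{gather*}
 \E(\sqrt{\xi_t}-1)^2\le\eps K^2t,\qquad
 \E\|\Phi^t_*f-f\|_{L^1}\le2K\sqrt{\eps t},\\
 \|f(\cdot+sq_i,\cdot)-f\|_{L^1}\le2K|s|.
\end{gather*}
\end{lemma}

\begin{proof}
The pullback $f^t=(f\circ\Phi^t)\Jac\Phi^t$ is a probability density, so
$\E\xi_t\le1$.  By stationarity, $\E\log|J_tv_0|$ is additive in $t$.  It is at
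most $\E\log\|J_t\|$, and hence at most $t\chi_1$.  Lemma~\ref{lem:entropy}
gives the first bound, together with
\begin{equation}\label{eq:hellinger}
 \E\int_M\bigl(\sqrt{f^t}-\sqrt f\bigr)^2=2-2\,\E\sqrt{\xi_t}\le\eps K^2t.
\end{equation}
The second bound follows from
$\|\Phi^t_*f-f\|_{L^1}=\|f-f^t\|_{L^1}\le2\|\sqrt{f^t}-\sqrt f\|_{L^2}$.

At a point where $f>0$, the variable $t^{-1/2}(\sqrt{f^t}-\sqrt f)$ converges
in law, as $t\to0$, to a centered Gaussian of variance
$\eps\sum_i(T_{q_i}\sqrt f)^2$.  Fatou's lemma and~\eqref{eq:hellinger} give
$\int_{\{f>0\}}(T_{q_i}\sqrt f)^2\le K^2$.  The gradient of $f$ vanishes where
$f=0$, so $\|T_{q_i}f\|_{L^1}\le2K$ by Cauchy--Schwarz.  Integrating along the
kick gives the third bound.
\end{proof}

\section{Finite words and growth rates}\label{sec:rate}

It remains to show that $K$ grows like a power of $1/\eps$.  In this section
$\eps$ is sufficiently small, and the constants $c,C>0$ do not depend on it.
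By~\eqref{eq:moment}, we can fix $\rho$ with $\mu(|x|\le\rho)\ge1/2$ for all
$\eps$.  Let $D=\{|x|\le\rho+1\}\times S$.

We use the Remez inequality of Brudnyi and Ganzburg~\cite{BG}.  For a nonzero
polynomial $P$ of degree at most $k$ on a convex body $\Omega\subset\R^m$,
\begin{equation}\label{eq:remez}
 \vol\bigl\{y\in\Omega:|P(y)|\le t\sup\nolimits_\Omega|P|\bigr\}
 \le4m\,t^{1/k}\vol\Omega\qquad(t>0).
\end{equation}

\begin{proposition}[Nonconcentration]\label{prop:nonconcentration}
There is $\kappa>0$, independent of $\eps$, such that for
$1\le L\le\eps^{-1/4}$ and every measurable $Z\subseteq D$,
\[
 \Prob(w_0\in Z)\le CKL^{-\kappa}(1+L\vol Z).
\]
\end{proposition}

\begin{proof}
We apply a word with small random kicks.  It nearly preserves $f$, but it
spreads every starting point over a set of controlled volume.

\emph{A single word.}  Let $D'=\{|x|\le\rho+2\}\times S$ and $p=\dim M\ge3$.
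Apply Lemma~\ref{lem:words} to the inviscid field $X_0$.  A word of full rank
at one starting point also has full rank nearby, so finitely many words
suffice for $D'$.  Merge their kicks into one list, ordered by time.  Since
unwanted kicks can be set to zero, the endpoint map $\Psi_\theta$ of the merged
word has the following property: for every $w\in D'$, the function
\[
 \Gamma(\theta,w)=\det\bigl(D_\theta\Psi_\theta(w)\,D_\theta\Psi_\theta(w)^*\bigr)
\]
is not identically zero in $\theta\in\R^m$.  It is real analytic.  By
compactness, there is an integer $s\ge1$ such that
$\max_{|\alpha|\le s}|\partial_\theta^\alpha\Gamma(0,w)|\ge c$ on $D'$.

Put $b=s(p+1)$, $\eta=L^{-1/(b+1)}$, and $\Theta=[-\eta,\eta]^m$.  We may
assume that $\eta$ is small, since the assertion is trivial for bounded $L$.
The Taylor polynomial of degree $2s$ of $\Gamma(\cdot,w)$ has supremum norm at
least $c\eta^s$ on $\Theta$, and the remainder is $O(\eta^{2s+1})$.
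By~\eqref{eq:remez}, we have $\Gamma\ge2\eta^{2s}$ outside a subset of $\Theta$
of relative volume at most $C\eta^{1/2}$.  Call the parameters with
$\Gamma\ge2\eta^{2s}$ \emph{good} for $w$.

\emph{The noisy word.}  Define $\Psi^\eps_\theta$ by the same kicks, using the
random flow between them.  The event
$\mathcal E=\{\sup_{t\le t_m}|W_t|\le\eps^{-1/4}\}$ has probability at least
$1-C\sqrt\eps$.  On it, the noise $\sqrt\eps\,QW$ is $O(\eps^{1/4})$.  By smooth
dependence for ordinary differential equations, the maps $\Psi^\eps_\theta$
and their inverses are then within $C\eps^{1/4}$ of $\Psi_\theta$ and their
inverses, in $C^2$ on bounded sets of pairs $(\theta,w)$.

The inviscid flow preserves $|x|$, so on $\mathcal E$ only points of $D'$ can
be mapped into $D$.  Moreover, $\eta^{2s}\ge\eps^{1/8}$, so the Gram
determinant for $\Psi^\eps$ is at least $\eta^{2s}$ at every good parameter.

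Fix $w\in D'$ and a path in $\mathcal E$.  Divide $\Theta$ into equal cubes
whose side $\ell$ is comparable to a sufficiently small multiple of $\eta^s$.
Consider a cube containing a good parameter, and work in a fixed finite atlas
covering the endpoints.  By Cauchy--Binet, some $p\times p$ submatrix of
$D_\theta\Psi^\eps$ has determinant at least $c\eta^s$ in absolute value at
that parameter.  Its inverse has norm at most $C\eta^{-s}$, and the submatrix
varies by at most $C\ell$ over the cube.  With the other $m-p$ coordinates
fixed, the endpoint map is therefore injective on the cube, with Jacobian at
least $c\eta^s$.

Hence the parameters in this cube with endpoint in $Z$ have relative volume
at most $C\ell^{-p}\eta^{-s}\vol Z\le C\eta^{-b}\vol Z$.  If $\theta$ is uniform
on $\Theta$ and independent of $(w_0,W)$, then
\[
 \Prob\bigl(\Psi^\eps_\theta(w_0)\in Z\bigr)
 \le C\bigl(\sqrt\eps+\eta^{1/2}+\eta^{-b}\vol Z\bigr).
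\]

\emph{Comparison with $f$.}  Pushforward by a diffeomorphism preserves $L^1$
distances, so the errors in Lemma~\ref{lem:invariance} add along the word.
The density of $\Psi^\eps_\theta(w_0)$ is thus within $CK(\eta+\sqrt\eps)$ of
$f$ in $L^1$.  Since $\sqrt\eps\le\eta$ and $\eta^{-b}=L\eta$, the assertion
holds with $\kappa=1/(2b+2)$.
\end{proof}

\begin{lemma}[Bounded stretching]\label{lem:stretching}
For $t>0$ and $1\le L\le\eps^{-1/4}$,
\[
 \Prob\bigl(w_0,w_t\in D,\ \|J_t\|>2L^2\bigr)\le C\bigl(KL^{-\kappa}+\eps K^2t\bigr).
\]
\end{lemma}

\begin{proof}
Suppose that
\[
 \xi_t\ge\tfrac14,\qquad f(w_0)\ge L^{-1},\qquad f(w_t)\le L,\qquad
 |J_tv_0|\ge L^{-1}\|J_t\|.
\]
Then~\eqref{eq:xi} gives $|J_tv_0|^n\le4L^2$, so $\|J_t\|\le2L^2$.  We bound
the probability that one of the four conditions fails while $w_0,w_t\in D$.

For the first, Lemma~\ref{lem:invariance} gives $4\eps K^2t$.  For the second,
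the bound is $L^{-1}\vol D$.  For the third, apply
Proposition~\ref{prop:nonconcentration} and stationarity to
$D\cap\{f>L\}$, whose volume is at most $L^{-1}$.  For the fourth, condition
on $W$.  Failure forces $|\langle v_0,e\rangle|<L^{-1}$, where $e$ is a top
right singular vector of $J_t$ and depends only on $x_0$.  This confines $w_0$
to a subset of $D$ of volume at most $C/L$, and
Proposition~\ref{prop:nonconcentration} applies again.
\end{proof}

The final step plays this bound against shear.  For the inviscid equation,
scaling symmetry makes $x_t+tF(x_t)$ a solution of the linearized equation,
so tangent vectors must grow at least linearly.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}\textup{(i)}]
Let $H=\eps^{-\gamma}$, and put
\[
 L=H^{2/\kappa},\qquad \tau=\lceil L^5\rceil,\qquad
 L_1=(\tau H^2)^{1/\kappa}.
\]
Each is bounded by a fixed power of $H$.  We can therefore fix $\gamma>0$ so
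small that, as $\eps\to0$,
\begin{equation}\label{eq:scales}
 L\le L_1\le\eps^{-1/4},\qquad \eps H^2\tau^2\to0,\qquad
 \sqrt\eps\,L_1^{2n}\tau^2\to0.
\end{equation}
Suppose that $K\le H$ along a sequence $\eps\to0$.

Let $\mathcal G$ be the event that $|x_0|\le\rho$ and
$\sup_{t\le\tau}|x_t|<\rho+1$.  Until $|x_t|$ reaches $\rho+1$, the drift and
the quadratic variation of $|x_t|^2$ accumulate at rate $O(\eps)$.  Since
$\eps\tau\to0$, Doob's inequality gives $\Prob(\mathcal G)\ge\frac12-o(1)$.
On $\mathcal G$, outside an event of probability $o(1)$,
\begin{equation}\label{eq:three}
 |F(x_\tau)|\ge L^{-2},\qquad \|J_\tau\|\le2L^2,\qquad
 \sup_{t\le\tau}\|J_t^{-1}\|<C_1L_1^{2n},
\end{equation}
for a constant $C_1$.  Indeed, $F$ is a nonzero quadratic map, so
by~\eqref{eq:remez} the subset of $D$ where $|F|<L^{-2}$ has volume at most
$C/L$.  The first bound follows from
Proposition~\ref{prop:nonconcentration}, because $KL^{-\kappa}\le H^{-1}$.  The
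second follows from Lemma~\ref{lem:stretching}.  For the third, apply that
lemma with $L_1$ at $t=1,\ldots,\tau$.  The total error is at most
$C(H^{-1}+\eps H^2\tau^2)$.  Gronwall's inequality between integer times gives
$\|J_t\|\le CL_1^2$ on $[0,\tau]$, and $\det J_t\ge1/2$ gives the bound on the
inverse.

Let $y_t=x_t+tF(x_t)$.  Since $R(x)x=2F(x)$, It\^o's formula
and~\eqref{eq:scaled} give
\[
 d\bigl(J_t^{-1}y_t\bigr)
 =\eps t\,J_t^{-1}\Bigl(AF(x_t)-R(x_t)Ax_t+\sum_iF(q_i)\Bigr)dt
  +\sqrt\eps\,J_t^{-1}\bigl(I+tR(x_t)\bigr)Q\,dW.
\]
Stop when $|x_t|\ge\rho+1$ or $\|J_t^{-1}\|\ge C_1L_1^{2n}$.  The stopped
increment over $[0,\tau]$ has $L^2$ norm at most
$CL_1^{2n}(\eps\tau^2+\sqrt\eps\,\tau^{3/2})$, which tends to zero
by~\eqref{eq:scales}.  So with positive probability $\mathcal G$ occurs,
\eqref{eq:three} holds, and $|J_\tau^{-1}y_\tau|\le\rho+1$.  Then
\[
 L^3\le\tau|F(x_\tau)|\le|y_\tau|+|x_\tau|\le(2L^2+1)(\rho+1),
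\]
which is false for large $L$.

Hence $K>\eps^{-\gamma}$ for all small $\eps$.  Since
$\chi_1/\eps=\lambda_1/\nu$ and $\eps=\nu^{3/2}$, definition~\eqref{eq:xi}
gives $n\lambda_1/\nu>\nu^{-3\gamma}-1-2\tr A$.  The theorem follows with
$\delta=2\gamma$.
\end{proof}

\section{Discussion}\label{sec:discussion}

The particular form of the Navier--Stokes nonlinearity enters only in
Section~\ref{sec:triads}.  The other arguments apply to any energy-conserving,
translation-equivariant quadratic system without a zero mode, with positive
definite damping and saturating forcing.  For such a system, chaos follows
from the two conditions of Theorem~\ref{thm:criterion}.

Our constants $\delta$ and $\nu_0$ depend on $N$, so the result concerns each
fixed truncation and does not pass to the partial differential equation.  The
exponent $\delta$ is determined by the dimension and by the vanishing order of
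one Gram determinant, and we do not expect it to be sharp.  It remains to
decide whether $\lambda_1$ stays bounded away from zero as $\nu\to0$, and to
find bounds that are uniform in the cutoff.

\end{document}
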